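\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\H{{\mathcal{H}}}
\def\K{{\mathcal{K}}}
\def\N{{\mathcal{N}}}
\def\phi{\varphi}
\def\epsilon{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}
\baselineskip 16pt
\title{Analyticity and nodal sets on contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Eswarathasan and Letrouit found that Yau's bound for nodal sets fails for sub-Laplacians. We prove the sharp substitute on compact real analytic contact manifolds: the nodal measure lies between $c\sqrt\lambda$ and $C\lambda$. The proof also bounds the nodal measure of a harmonic function from below linearly in its doubling index.
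\end{abstract}
\maketitle
\pagestyle{myheadings}
\markboth{Analyticity and nodal sets}{Analyticity and nodal sets}

\section{Introduction}

In \cite{EL}, S. Eswarathasan and C. Letrouit began the study of the nodal sets $Z_u=\{u=0\}$ of real solutions of
$$\Delta u+\lambda u=0,$$
where $\Delta$ is a sub-Laplacian on a compact manifold. They proved that $Z_u$ meets every ball of radius $C\lambda^{-1/2}$, and found on a quotient of the Heisenberg group that its measure need not be $O(\sqrt\lambda)$. So Yau's conjecture, which for real analytic Riemannian metrics is a theorem of Donnelly and Fefferman \cite{DF}, does not carry over, and one asks what replaces it.

We answer this question for real analytic contact structures, and in particular for strictly pseudoconvex real analytic CR manifolds. Let $M$ be a compact connected manifold of dimension $2n+1$, without boundary. Let it carry a contact distribution $H$, a metric on $H$ and a positive density, all real analytic, and put $\Delta=\operatorname{div}\nabla_H$. For the Carnot--Carath\'eodory distance, $M$ has dimension $Q=2n+2$. We write $\sigma$ for the Hausdorff measure of dimension $Q-1$ in this distance, and $\H^{2n}$ for Hausdorff measure in a fixed Riemannian metric.

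\begin{theorem}\label{main}
There are $c,C>0$ such that every real eigenfunction $u$ of $-\Delta$ with eigenvalue $\lambda>0$ satisfies
$$c\sqrt\lambda\ \le\ \sigma(Z_u)\ \le\ C\,\H^{2n}(Z_u)\ \le\ C^2\lambda .$$
The order of vanishing of $u$ at any point is at most $C\lambda$.
\end{theorem}

Neither exponent can be improved, for either measure, as examples like those of \cite{EL} show. On the three-dimensional torus take $\Delta=\partial_\theta^2+(\cos\theta\,\partial_x+\sin\theta\,\partial_y)^2$. The function $\sin k\theta$ has $\lambda=k^2$ and vanishes on $2k$ parallel tori. If $\psi_k>0$ is the ground state of $-\partial_\theta^2+k^2\cos^2\theta$, then $\psi_k(\theta)\sin kx$ vanishes on $2k$ congruent tori, and a trial function of width $k^{-1/2}$ gives $\lambda\le Ck$.

The lower bound comes from a local statement. Let $G$ be the Heisenberg group $\R^d=\R^{2n}_z\times\R_t$, with left invariant fields
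$$X_j=\partial_{z_j}-\tfrac12z_{n+j}\partial_t,\qquad X_{n+j}=\partial_{z_{n+j}}+\tfrac12z_j\partial_t,\qquad T=\partial_t=[X_j,X_{n+j}],$$
and $Q=d+1$. We also allow $G$ to be Euclidean space $\R^d$, $d\ge2$, with $X_j=\partial_j$ and $Q=d$. In both cases $B(x,r)$ is the Carnot--Carath\'eodory ball, $B_r=B(0,r)$, and $\sigma$ is defined as above. For $E\subset\R^d$, let $E^\delta$ be the set of points of $\C^d$ at Euclidean distance less than $\delta$ from $E$. The equation
\begin{equation}\label{eq}
\sum_{j,k}X_j(a_{jk}X_ku)+\lambda\rho u=0,\qquad\lambda\ge0,
\end{equation}
is called \emph{$\kappa$-admissible} in $\Omega$ if its coefficients are real, the matrix $a=(a_{jk})$ is symmetric with $a\ge\kappa^{-1}I$, and $a_{jk},\rho$ extend holomorphically to $\Omega^{1/\kappa}$ with modulus at most $\kappa$. Solutions are smooth by H\"ormander's theorem, and we take them real.

\begin{theorem}\label{local}
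Let $u\not\equiv0$ solve a $\kappa$-admissible equation in $B_4$ with $\lambda\le1$, and let $u$ vanish somewhere in $B_1$. Then
$$\sigma(Z_u\cap B_4)\ge c\,(1+N),\qquad N=\log\frac{\sup_{B_2}|u|}{\sup_{B_1}|u|},$$
where $c>0$ depends only on $\kappa$ and $G$.
\end{theorem}

For harmonic functions in $\R^d$, the bound by a positive constant was conjectured by Nadirashvili and proved by Logunov \cite{Lo}, who deduced Yau's lower bound from it. Logunov, Priya and Sartori \cite{LPS} reached $c_\epsilon N^{1-\epsilon}$ for $d\ge3$, and the linear bound is stated there as a conjecture. Theorem \ref{local} contains it. On the Heisenberg group we know of no earlier proof even of the bound by a constant.

Analyticity of the solutions of \eqref{eq} is due to Tartakoff \cite{Ta} and Treves \cite{Tr}. We need it with constants uniform in the scale and with the exact dependence on $\lambda$. For this we take up the idea of Derridj and Tartakoff \cite{DT}, which grew out of \cite{Ta}. They localize powers of $T$ by putting correction terms on both sides of the cut-off function, so that brackets with the horizontal fields leave a horizontal field available for the estimate. In their notation, the first correction from each side gives the vector field $\phi T+\phi'(zL+\bar z\bar L)$, whose brackets with $L$ and $\bar L$ contain no $T$. We use powers of such a field, with a polynomial $\phi$ that vanishes to second order on a sphere. The higher corrections then appear by themselves.

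From the holomorphic extension to the upper bound we follow \cite{DF}. Their lower bound uses that most balls of radius $\lambda^{-1/2}$ have bounded doubling index, and this fails for the second example above. We show instead that a large doubling index forces a large horizontal logarithmic derivative on a set of definite measure, and that most points of this set lie near a change of sign. The method does not cover coefficients that are merely smooth, or distributions other than contact ones.

\section{The a priori estimate and two observations}

Unless stated otherwise, constants depend only on $\kappa$ and $G$. Let $D$ be the Euclidean unit ball, and put $\|f\|_X^2=\int_D(|f|^2+\sum|X_jf|^2)$. For $f,g,w\in C^\infty(\overline D)$ with $w=0$ on $\partial D$, and $a\ge\kappa^{-1}I$, we have
\begin{equation}\label{apriori}
\|w\|_X^2\le C\int_D\langle aXw,Xw\rangle,
\end{equation}
\begin{equation}\label{Test}
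\Big|\int_Dg\,(Tf)\,w\Big|\le C\|g\|_{C^1}\|f\|_X\|w\|_X .
\end{equation}
The first follows by integrating along the trajectories of $X_1$. For the second, write $T=[X_1,X_{n+1}]$ and integrate by parts once.

We observe first that admissibility survives rescaling. Put $\tau_{x,r}(z,t)=x\cdot(rz,r^2t)$, or $\tau_{x,r}(y)=x+ry$ in the Euclidean case. This affine map takes $B_1$ onto $B(x,r)$ and multiplies $\sigma$ by $r^{Q-1}$. For $r\le1$ and $x$ in a fixed bounded set, its linear part has norm at most $Cr$. Hence $u\circ\tau_{x,r}$ solves a $C\kappa$-admissible equation, with coefficients $a\circ\tau_{x,r}$, $\rho\circ\tau_{x,r}$ and with $\lambda r^2$ in place of $\lambda$.

We observe next that oscillation can be detected on horizontal lines. The flow of $X_j$ is the right translation $x\mapsto xe^{sX_j}$. It preserves Lebesgue measure, and its trajectories are straight lines. There is $C_1\ge2$ such that each $g\in B_{2r}$ is a product of a fixed number of factors $e^{s_iX_{j_i}}$ with $\sum|s_i|\le(C_1-1)r$. Indeed, one factor adjusts each horizontal coordinate, and a commutator of four more adjusts $t$.

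\begin{lemma}\label{sep}
Let $E_0,E_1\subset B_r$ be measurable. There is $c_r>0$, depending only on $r$ and $G$, with the following properties.

{\rm(a)} If $W:B_{2C_1r}\to[0,1]$ is measurable, $W=0$ on $E_0$ and $W=1$ on $E_1$, then for some $j$ and some $|s_0|\le C_1r$,
$$\int_{B_{C_1r}}|W(xe^{s_0X_j})-W(x)|\,dx\ge c_r|E_0||E_1| .$$

{\rm(b)} If $v$ is continuous in $B_{2C_1r}$, negative on $E_0$ and positive on $E_1$, then $\sigma(Z_v\cap B_{2C_1r})\ge c_r|E_0||E_1|$.
\end{lemma}

\begin{proof}
We have $|E_0||E_1|\le\int_{B_{2r}}\int_{B_r}|W(xg)-W(x)|\,dx\,dg$. Choose $g$ for which the inner integral is at least its mean, factor $g$ as above, and telescope. Since right translations preserve measure, this gives (a).

For (b), let $W$ be the indicator function of $\{v>0\}$. If the integrand in (a) is not zero at $x$, the segment from $x$ to $xe^{s_0X_j}$ meets $Z_v$. The points $x$ whose segment meets a given set of diameter at most $\epsilon\le r$ lie in $C_r/\epsilon$ right translates of a ball of radius $2\epsilon$. They therefore have measure at most $C_r\epsilon^{Q-1}$. Sum over a covering of $Z_v\cap B_{2C_1r}$.
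\end{proof}

\section{The localization of powers of $T$}

For a function $\phi$ on the Heisenberg group, the localization of $T$ is
$$T_\phi=\phi T+\sum_{j=1}^n\big((X_{n+j}\phi)X_j-(X_j\phi)X_{n+j}\big).$$
The two corrections cancel the term $(X_k\phi)T$ in the bracket with $X_k$, for $k>n$ and for $k\le n$ respectively. What remains is
\begin{equation}\label{comm}
[T_\phi,X_k]=-\sum_{j=1}^n\big((X_kX_{n+j}\phi)X_j-(X_kX_j\phi)X_{n+j}\big).
\end{equation}
For $\xi\in\R^d$ let $V_\xi=T_\phi$ with
$$\phi(x)=(1-|x|^2)^2\Big(\xi_d+\sum_{j=1}^n(\xi_jz_{n+j}-\xi_{n+j}z_j)\Big),\qquad x=(z,t).$$
In the Euclidean case let $V_\xi=(1-|x|^2)\,\xi\cdot\partial$. In both cases $V_\xi$ is a polynomial vector field, linear in $\xi$, which vanishes on $\partial D$ and equals $\xi$ at the origin. By \eqref{comm}, its flow preserves the span of the $X_j$. Thus $V_\xi^pu$ vanishes on $\partial D$ for every $p\ge1$, and can be put into \eqref{apriori} with no further cut-off. Analytic fields tangent to a boundary were used by Komatsu \cite{Ko}, and the idea of deriving analyticity from a family of changes of variables is familiar from Angenent \cite{An}.

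\begin{proposition}\label{ext}
Let \eqref{eq} be $\kappa$-admissible in $\Omega$, and let $\K$ be a compact set with $B(x,1)\subset\Omega$ for all $x\in\K$. There are $\delta,C>0$, depending only on $\kappa$, $G$ and $\K$, such that every bounded solution extends holomorphically to $\K^\delta$ with
\begin{equation}\label{final}
\sup_{\K^\delta}|u|\le Ce^{C\lambda}\sup_\Omega|u| .
\end{equation}
\end{proposition}

\begin{proof}
Extensions to complex balls with real centers agree where the balls overlap. After applying $\tau_{x,r}$ with a fixed small $r$, we may therefore assume that $\K=\{0\}$, $\Omega=2D$ and $\sup_\Omega|u|=1$. Caccioppoli's inequality gives $\|u\|_X\le C(1+\lambda)^{1/2}$.

Fix $|\xi|\le1$, put $V=V_\xi$, and let $\Phi_s$ be the flow of $V$. It maps $\overline D$ onto itself, and $X(f\circ\Phi_s)=\Gamma_s\,(Xf)\circ\Phi_s$ with an invertible matrix $\Gamma_s(x)$. Let $w\in C^\infty(\overline D)$ vanish on $\partial D$. Testing \eqref{eq} with $w\circ\Phi_s^{-1}$ and changing variables, we get
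\begin{equation}\label{weak}
\int_D\langle a^sX(u\circ\Phi_s),Xw\rangle=\lambda\int_D\rho^s\,(u\circ\Phi_s)\,w .
\end{equation}
Here $a^s=J_s\,{}^t\Gamma_s^{-1}(a\circ\Phi_s)\Gamma_s^{-1}$ and $\rho^s=J_s\,\rho\circ\Phi_s$, with $J_s$ the Jacobian of $\Phi_s$. By Cauchy's existence theorem, $a^s(x)$ and $\rho^s(x)$ are holomorphic and bounded for $(s,x)$ in a fixed complex neighborhood of $\{0\}\times\overline D$, uniformly in $\xi$. So their Taylor coefficients $a_l,\rho_l$ in $s$ have $C^1(\overline D)$ norm at most $C^{l+1}$, and $a_0=a$.

Put $u_p=V^pu/p!$ and $y_p=\|u_p\|_X$. For $p\ge1$, take the coefficient of $s^p$ in \eqref{weak}, and then let $w=u_p$:
$$\int_D\langle aXu_p,Xu_p\rangle=-\sum_{l=1}^p\int_D\langle a_lXu_{p-l},Xu_p\rangle+\lambda\sum_{l=0}^p\int_D\rho_lu_{p-l}u_p .$$
In the last sum, for $l<p$, write $u_{p-l}=Vu_{p-l-1}/(p-l)$. The part of $V$ containing $T$ is estimated by \eqref{Test}, and the horizontal part by the Schwarz inequality. With \eqref{apriori} we obtain, for some $C\ge1$,
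$$y_p\le\sum_{l=1}^pC^{l+1}y_{p-l}+\lambda\sum_{l=0}^{p-1}C^{l+1}\frac{y_{p-l-1}}{p-l}+\lambda C^{p+1}y_0 .$$
Let $Y(s)=\sum_{p=0}^qy_ps^p$ and $0\le s\le s_1=1/(4C^2)$. Multiplying by $s^p$ and summing over $1\le p\le q$ gives
$$Y(s)\le(1+\lambda)y_0+\tfrac13Y(s)+2C\lambda\int_0^sY .$$
By Gronwall's inequality, $Y(s_1)\le2e^{2\lambda}y_0$ for every $q$. Hence
\begin{equation}\label{powers}
\|V_\xi^pu\|_{L^2(D)}\le Ce^{C\lambda}\,s_1^{-p}\,p!\,,\qquad|\xi|\le1,\quad p\ge0 .
\end{equation}

It remains to pass from \eqref{powers} to the extension. Write $V_\xi^pu/p!=\sum_{|\alpha|=p}c_\alpha(x)\xi^\alpha$. By polarization, a homogeneous polynomial of degree $p$ with values in a Banach space, bounded by $1$ on the real unit ball, is bounded by $(2e)^p$ on the complex unit ball. Cauchy's inequalities then give $\|c_\alpha\|_{L^2(D)}\le C^{|\alpha|+1}e^{C\lambda}$. So for a fixed small $\delta_1$,
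$$\int_D\sum_\alpha|c_\alpha(x)|\,\delta_1^{|\alpha|}\,dx\le Ce^{C\lambda}.$$
Taylor's formula along the flow, with the remainder estimated by \eqref{powers}, shows that
$$u(\exp(V_\xi)x)=\sum_\alpha c_\alpha(x)\xi^\alpha$$
in $L^2(D)$ for real $\xi$ with $|\xi|\le\delta_1$. For almost every $x$ both sides are continuous in $\xi$, so for almost every $x$ the identity holds for all these $\xi$.

Since $V_\xi(0)=\xi$, the equation $y=\exp(V_\xi)x$ has a holomorphic solution $\xi=\xi(y,x)$ for $|x|,|y|<\delta$. It is real at real points, and $|\xi|\le\delta_1$ if $\delta$ is small. The mean of $\sum c_\alpha(x)\xi(y,x)^\alpha$ over real $x$ with $|x|<\delta$ is holomorphic in $y$, is bounded by $Ce^{C\lambda}$, and equals $u(y)$ for real $y$.
\end{proof}

\section{Growth along lines}

This section concerns holomorphic functions only. Parts (a) and (b) of the next two lemmas are variants of results in \cite{DF}. Part (c) of the first is the point on which Theorem \ref{local} turns. Its proof uses the bounded argument of a Herglotz function, a device from the theory of reflectionless measures (see \cite{PR}).

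\begin{lemma}\label{one}
Let $I\subset[-\ell,\ell]$ be a compact interval and $N\ge1$. Let $f$ be holomorphic in $I^\delta$, with $|f|\le1$ and $\max_I|f|\ge e^{-N}$. The following hold, with constants that depend on $\ell$ and $\delta$.

{\rm(a)} $f$ has at most $CN$ zeros on $I$, counted with multiplicity, and $\int_I\log(1/|f|)\le CN$.

{\rm(b)} If $A,\epsilon>0$ and $A/N\le\delta/2$, then $\max_{|w|\le A/N}|f(s+w)|\le C_{A,\epsilon}|f(s)|$ for all $s\in I$ outside a set of measure $\epsilon$.

{\rm(c)} For each $\eta>0$ there is $c>0$, depending also on $I$, such that if
$$\int_I\big|N^{-1}\log|f|-\gamma\big|\,ds\ge\eta\quad\text{for every }\gamma\in\R,$$
then $|f'|\ge cN|f|$ on a subset of $I$ of measure at least $c$.
\end{lemma}

\begin{proof}
By Jensen's inequality, $f$ has $J\le CN$ zeros $b_1,\dots,b_J$ in $I^{3\delta/4}$. Write $f=e^h\prod(z-b_j)$ there. The maximum principle in $I^{7\delta/8}$ gives $\Re h\le CN$, and $\Re h\ge-CN$ at a point of $I$ where $|f|$ is largest. By Harnack's inequality, after subtracting a multiple of $2\pi i$ from $h$, we have $|h|+|h'|\le CN$ in $I^{2\delta/3}$. This proves (a).

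Since $|1+\zeta|\le\exp(\Re\zeta+|\zeta|^2/2)$, we have
$$\Big|\frac{f(s+w)}{f(s)}\Big|\le\exp\Big(CN|w|+|w|\Big|\sum\frac1{s-b_j}\Big|+|w|^2\sum\frac1{|s-b_j|^2}\Big).$$
Remove the points within $\epsilon/(8J)$ of some $\Re b_j$. On the rest of $I$, the second sum has integral at most $CJ^2/\epsilon$. For the first sum, let $g$ be $i$ times the sum of $(z-b_j)^{-1}$ over the $j$ with $\Im b_j\le0$. Then $\Re g\ge0$ in the upper half plane, so $|g|^{1/2}\le\sqrt2\,\Re g^{1/2}$, and the Poisson integral gives
$$\int_I|g|^{1/2}\le C|g(i)|^{1/2}\le CJ^{1/2}.$$
The other $b_j$ are treated by conjugation. By Chebyshev's inequality, the two sums are bounded by $C_\epsilon N$ and $C_\epsilon N^2$ outside a set of measure $\epsilon$. This proves (b).

Suppose (c) is false. Then there are $f_k,N_k$ satisfying the hypotheses for which $f_k'/(N_kf_k)\to0$ in measure on $I$. In the factorization of $f_k$, replace each zero in the open upper half plane by its conjugate. This does not change the modulus on $I$. Let $\nu_k$ be $N_k^{-1}$ times the counting measure of the new zeros. In $\omega=I^{\delta/2}\cap\{\Im z>0\}$ put
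$$U_k=\frac{\Re h_k}{N_k}+\int\log|z-b|\,d\nu_k(b),\qquad g_k=\frac{h_k'}{N_k}+\int\frac{d\nu_k(b)}{z-b}.$$
On $I$ we have $U_k=N_k^{-1}\log|f_k|$, and $\Re g_k=U_k'\to0$ in measure.

Pass to a subsequence along which $h_k/N_k$ converges uniformly in $I^{\delta/2}$ and $\nu_k$ converges weakly. Then $U_k\to U$ and $g_k\to g=U_x-iU_y$ locally uniformly in $\omega$. The map $b\mapsto\log|\cdot-b|$ is continuous from $\C$ into $L^1(I)$. Therefore $U_k\to U$ also in $L^1(I)$, and $U(\cdot+iy)\to U$ in $L^1(I)$ as $y\downarrow0$.

For a fixed constant $C_2$, the functions $F_k=ig_k+C_2$ satisfy $\Re F_k\ge1$ in $\omega$. So $\theta_k=\arg F_k$ is harmonic and $|\theta_k|\le\pi/2$. On $I$, except at the zeros of $f_k$, we have $|\theta_k|\le|\Im F_k|=|U_k'|$, which tends to $0$ in measure. Represent $\theta_k$ by harmonic measure and let $k\to\infty$. We find that $|\arg(ig+C_2)|$ is at most $\pi/2$ times the harmonic measure of $\partial\omega\setminus I$. It thus tends to $0$ at every interior point of $I$.

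By the reflection principle, $\log(ig+C_2)$ continues holomorphically across the interior of $I$ and is real there. Hence $g$ continues too, and $U_x=\Re g=0$ there. So $U$ is constant almost everywhere on $I$. Since $U_k\to U$ in $L^1(I)$, this contradicts the hypothesis of (c).
\end{proof}

In several variables we use the inequality of Brudnyi and Ganzburg \cite{BG}. Let $P$ be a real polynomial of degree at most $p$, let $\mathcal B\subset\R^d$ be a Euclidean ball, and let $E\subset\mathcal B$ have positive measure. Then
\begin{equation}\label{remez}
\sup_{\mathcal B}|P|\le\Big(\frac{1+\sqrt\beta}{1-\sqrt\beta}\Big)^p\sup_E|P|,\qquad\beta=\Big(1-\frac{|E|}{|\mathcal B|}\Big)^{1/d}.
\end{equation}

\begin{lemma}\label{several}
Let $\K\subset\R^d$ be a closed cube and $N\ge1$. Let $F$ be holomorphic in $\K^\delta$ and real at real points, with $|F|\le1$ and $|F(x_*)|\ge e^{-N}$ for some $x_*\in\K$. The following hold, with constants that depend on $\K$ and $\delta$.

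{\rm(a)} The integral $\int_\K\log(1/|F|)$, the measure $\H^{d-1}(Z_F\cap\K)$, and the order of vanishing of $F$ at any point of $\K$ are at most $CN$.

{\rm(b)} If $A,\epsilon>0$ and $N$ is large, depending on $A$ and $\epsilon$, then
$$\max_{h\in\C^d,\ |h|\le A/N}|F(x+h)|\le C_{A,\epsilon}|F(x)|$$
for all $x\in\K$ outside a set of measure $\epsilon$.

{\rm(c)} If $0<\eta\le1$ and $N\ge2/\eta$, then $|F|\ge e^{-\eta N}|F(x_*)|$ on a subset of $\{x\in\R^d:|x-x_*|<\delta/4\}$ of measure at least $c_\eta>0$.
\end{lemma}

\begin{proof}
(a) Apply Lemma \ref{one}(a) to the segments issuing from $x_*$. This bounds the order of vanishing. In polar coordinates it also bounds the integral, even over the real $\delta/8$-neighborhood $\K'$ of $\K$. On a segment crossing $\K$ parallel to an axis, the number of zeros is at most $C(1+\int\log(1/|F|))$, the integral being taken over that segment. The set $Z_F\cap\K$ lies in countably many smooth hypersurfaces. So its measure is at most the sum, over the $d$ axes, of the integrals of these numbers \cite[3.2.27]{Fe}.

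(b) Let $A',\epsilon'>0$, let $e$ be a real unit vector, and put $I=[-\delta/8,\delta/8]$. By (a), $|F(x)|\ge e^{-CN/\epsilon'}$ for $x\in\K'$ outside a set of measure $\epsilon'$. For such $x$ apply Lemma \ref{one}(b) to $s\mapsto F(x+se)$ on $I$, with $CN/\epsilon'$ in place of $N$. Integrating over $x\in\K'$, we find that
\begin{equation}\label{dir}
\max_{|w|\le A'/N}|F(y+we)|\le C_{A',\epsilon'}|F(y)|
\end{equation}
for all $y\in\K$ outside a set of measure $C\epsilon'$. By Fubini's theorem, for $y$ outside a set of measure $2C\epsilon'$, \eqref{dir} holds for at least half of all directions $e$.

Fix such a $y$, and let $P_p$ be the homogeneous term of degree $p$ in the Taylor series of $F$ at $y$. By Cauchy's inequality, $|P_p|\le C_{A',\epsilon'}|F(y)|(N/A')^p$ on half of the real unit ball. By \eqref{remez} and polarization, the same bound holds on the complex unit ball with an extra factor $C_d^p$. Take $A'=2C_dA$ and $\epsilon'=\epsilon/(2C)$, and sum over $p$.

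(c) Let $\mathcal B$ be the ball in the statement and $P$ the Taylor polynomial of $F$ at $x_*$ of degree $p=\lceil3N\rceil\le4N$. Then $|F-P|\le4^{-p}\le e^{-\eta N}|F(x_*)|$ on $\mathcal B$. Let $E\subset\mathcal B$ be the set where the asserted inequality fails; we may assume $|E|>0$. On $E$ we have $|P|\le2e^{-\eta N}|P(x_*)|\le e^{-\eta N/2}|P(x_*)|$. So \eqref{remez} gives $(1+\sqrt\beta)/(1-\sqrt\beta)\ge e^{\eta/8}$, which bounds $|\mathcal B\setminus E|=\beta^d|\mathcal B|$ from below.
\end{proof}

\section{Growth and changes of sign}

We now prove Theorem \ref{local}. Two standard facts will be used. The first is Bony's strong maximum principle \cite{Bo}: a nonnegative solution of \eqref{eq} in a connected open set which has a zero vanishes identically. (To have the zero order term of the right sign, note that for $\lambda\le1$ such a solution satisfies $\sum X_j(a_{jk}X_ku)-\kappa u\le0$.) The second is Liouville's theorem \cite[\S5.8]{BLU}: if $a^0$ is constant and positive definite, every nonnegative solution of $\sum a^0_{jk}X_jX_kv=0$ on all of $G$ is constant.

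Put $S(x,r)=\sup_{B(x,r)}|u|$. Let $R'=6C_1+2$, and fix a closed cube $\K\supset B_{R'}$. Fix an integer $R$ such that $B(x,1)\subset B_R$ for all $x\in\K$, and put $\Lambda=2^{Q+1}R$. We begin with a ball in which the growth is stable, in the terminology of \cite{LPS}.

\begin{proposition}\label{stable}
There are $N_0\ge4$ and $c>0$ with the following property. Let $u\not\equiv0$ solve a $\kappa$-admissible equation in $B_R$ with $\lambda\le1$. If $N\ge N_0$ and
$$S(0,2)=e^NS(0,1),\qquad S(0,R)\le e^{\Lambda N}S(0,1),$$
then $\sigma(Z_u\cap B_R)\ge cN$.
\end{proposition}

\begin{proof}
By Proposition \ref{ext}, $F=u/(CS(0,R))$ is holomorphic in $\K^\delta$ with $|F|\le1$. Moreover $\sup_{B_1}|F|\ge e^{-\Lambda'N}$ for a constant $\Lambda'\ge1$. The lemmas of the last section will be used with $\Lambda'N$ in place of $N$. We claim first that, for a constant $c_0>0$,
\begin{equation}\label{grad}
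E=\{x\in B_{R'}:|Xu(x)|\ge c_0N|u(x)|\}\quad\text{has measure at least }c_0 .
\end{equation}

Let $|u(x_*)|=S(0,2)$ with $x_*\in\overline{B_2}$. Decrease $\delta$ so that the real points within $\delta/4$ of $\overline{B_2}$ lie in $B_3$. By Lemma \ref{several}(c), we have $|u|\ge e^{N/2}S(0,1)$ on a set $E_1\subset B_3$ of measure at least $c$. The function
$$W=\min\Big(1,\ \frac2N\log^+\frac{|u|}{S(0,1)}\Big)$$
is $0$ on $B_1$ and $1$ on $E_1$. Take $j$ and $s_0$ from Lemma \ref{sep}(a), with $r=3$. As the flow preserves measure,
$$\int_{B_{3C_1+1}}\int_{-1}^1\big|W(xe^{(s+s_0)X_j})-W(xe^{sX_j})\big|\,ds\,dx\ge c .$$
The inner integral is at most $2$, so it is at least $c'>0$ for all $x$ in a set of measure at least $c'$.

For such $x$ put $f(s)=F(xe^{sX_j})$ and $I=[-3C_1-1,3C_1+1]$. Then $f$ is holomorphic in a fixed neighborhood of $I$, with $|f|\le1$. Since $W$ is not identically zero on the segment, $\max_I|f|\ge e^{-\Lambda'N}$. Since $W$ is a function of $N^{-1}\log|F|$ with Lipschitz constant $2$,
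$$\int_I\big|N^{-1}\log|f|-\gamma\big|\,ds\ge c'/4\quad\text{for every }\gamma .$$
By Lemma \ref{one}(c), $|X_ju|\ge cN|u|$ at $xe^{sX_j}$ for $s$ in a subset of $I$ of measure at least $c$. Integration in $x$ proves \eqref{grad}.

Suppose now that the proposition is false. Then there are solutions $u_k$ satisfying its hypotheses, with $N_k\to\infty$ and $\sigma_k=\sigma(Z_{u_k}\cap B_R)=o(N_k)$. Choose integers $A_k\to\infty$ so slowly that $A_k\le N_k$, that $A_k^Q\sigma_k/N_k\to0$, and that Lemma \ref{several}(b) applies for each $A=1,\dots,A_k$ with $\epsilon=2^{-A-1}c_0$. Remove the exceptional sets and the zeros of $u_k$ from the set in \eqref{grad}. There remains a set $E_k'$ of measure at least $c_0/2$ on which
\begin{equation}\label{good}
\max_{h\in\C^d,\ |h|\le A/N_k}|u_k(x+h)|\le C_A|u_k(x)|,\qquad A=1,\dots,A_k,
\end{equation}
with $C_A$ independent of $k$. By Fubini's theorem,
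$$\int_{E_k'}\sigma\big(Z_{u_k}\cap B(x,A_k/N_k)\big)\,dx\le C(A_k/N_k)^Q\sigma_k=o(N_k^{1-Q}).$$
So there are points $x_k\in E_k'$ such that $v_k=u_k\circ\tau_{x_k,1/N_k}/u_k(x_k)$ satisfies
\begin{equation}\label{small}
\sigma(Z_{v_k}\cap B_{A_k})\to0 .
\end{equation}

By \eqref{good}, the $v_k$ are bounded on each compact subset of $\C^d$, for large $k$. A subsequence converges locally uniformly to an entire function $v$, with $v(0)=1$ and $|Xv(0)|\ge c_0$. Along a further subsequence the rescaled matrices $a$ converge to a constant matrix $a^0\ge\kappa^{-1}I$, and the zero order terms tend to $0$. Thus $v$ is a nonconstant solution of $\sum a^0_{jk}X_jX_kv=0$ on $G$. By Liouville's theorem it takes both signs. Hence there are two fixed balls on which, for all large $k$, $v_k$ is respectively positive and negative. Lemma \ref{sep}(b) now contradicts \eqref{small}.
\end{proof}

A ball of stable growth is found by a point selection, of the kind usual in blow-up arguments.

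\begin{proof}[Proof of Theorem \ref{local}]
By Proposition \ref{ext} and rescaling, $u$ is analytic in $B_4$. Its order of vanishing is therefore bounded on $\overline{B_3}$. Also $B(y,r)$ contains a Euclidean ball of radius $cr^2$ about $y$. Hence $S(y,r)\ge c_ur^{p}$ for $y\in B_3$ and $r\le1/4$, where $c_u>0$ and $p$ depend on $u$. So the doubling index
$$\N(y,r)=\log\frac{S(y,2r)}{S(y,r)}$$
is at most $C_u\log(1/r)$ for these $y$ and $r$.

Any point of $B(x,qr)$, with $q$ an integer, is reached from $x$ in $q$ steps of length at most $r$ along a geodesic. Consecutive points $y,y'$ satisfy $B(y',r)\subset B(y,2r)$. Therefore
\begin{equation}\label{chain}
\log\frac{S(x,qr)}{S(x,r)}\le q\sup_{y\in B(x,qr)}\N(y,r)
\end{equation}
whenever $B(x,(q+2)r)\subset B_3$. Put $r_0=1/(8R)$ and $N_*=\sup_{y\in B_2}\N(y,r_0)$. By \eqref{chain}, $N\le16RN_*$. Let $N_0$ be the constant of Proposition \ref{stable} for the class $C\kappa$ of the rescaled equations.

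Suppose first that $N_*\ge2N_0$. Choose $x_0\in B_2$ with $\N(x_0,r_0)\ge N_*/2$, and put $r_i=2^{-i}r_0$. Given $x_i$, we stop if
$$S(x_i,Rr_i)\le e^{\Lambda\N(x_i,r_i)}S(x_i,r_i).$$
Otherwise \eqref{chain}, with $r=r_{i+1}$ and $q=2R$, gives a point $x_{i+1}\in B(x_i,Rr_i)$ with
$$\N(x_{i+1},r_{i+1})>2^Q\N(x_i,r_i).$$
The centers move by less than $1/4$ in all, so every ball used lies in $B_3$. The process stops, because $\N(x_i,r_i)$ grows at most linearly in $i$. At the last step $\N(x_i,r_i)\ge2^{Qi}N_*/2\ge N_0$, and Proposition \ref{stable} applies to $u\circ\tau_{x_i,r_i}$. It gives
$$\sigma(Z_u\cap B_4)\ge c\,r_i^{Q-1}\N(x_i,r_i)\ge c\,r_0^{Q-1}N_*/2\ge c'(1+N).$$

Suppose next that $N_*<2N_0$. Then $N$ is bounded, and we need only a positive lower bound. Let $x\in B_1$ be a zero of $u$, and put $v=u\circ\tau_{x,r_0}/S(x,r_0)$. By \eqref{chain},
$$v(0)=0,\qquad\sup_{B_1}|v|=1,\qquad\sup_{B_R}|v|\le e^{2RN_0}.$$
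Suppose there were a sequence of such functions $v_k$ with $\sigma(Z_{v_k}\cap B_R)\to0$. By Proposition \ref{ext} and Montel's theorem, a subsequence would converge in a complex neighborhood of $\overline{B_3}$, and so would the coefficients. The limit solves an admissible equation, vanishes at $0$, and is not identically zero. By the strong maximum principle it takes both signs in $B_3$. As before, this contradicts Lemma \ref{sep}(b).
\end{proof}

\section{The end of the proof}

We turn to Theorem \ref{main}. By Darboux's theorem in the analytic category, $H$ is locally spanned by the Heisenberg fields $X_j$. These have divergence zero, so the eigenvalue equation takes the form \eqref{eq}. Here $\rho>0$ is the density, and $a$ is $\rho$ times the inverse of the matrix of the metric.

Fix a closed cube $\K\supset B_1$ and a radius $R_1$ such that $B(x,5)\subset B_{R_1}$ for $x\in\K$. After composing with dilations, we obtain finitely many charts whose balls $B_1$ cover $M$. In each of them the equation is $\kappa$-admissible in $B_{R_1}$ and $\rho\ge\kappa^{-1}$. The distances of $M$ and of $G$ are locally comparable, and hence so are the two measures $\sigma$. Constants now depend on $M$ and $\Delta$. Since the spectrum is discrete, $\lambda\ge c$.

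For the lower bound, suppose that $u$ has no zero in $B(x,r)$, where $x\in B_1$ and $r\le1$. Let $\chi\in C_0^\infty(B(x,r))$ be a rescaled copy of a fixed cut-off function. Testing the equation with $\chi^2/u$ gives
$$\lambda\int\rho\chi^2=\int\langle aXu,X(\chi^2/u)\rangle\le\int\langle aX\chi,X\chi\rangle\le Cr^{-2}\int\rho\chi^2 .$$
So for a suitable $C_3$, every such ball of radius $r=C_3\lambda^{-1/2}$ contains a zero, as in \cite{EL}, provided $r\le1$. We apply Theorem \ref{local} to $u\circ\tau_{x,r}$, absorbing the constant $\lambda r^2$ into $\rho$. This gives $\sigma(Z_u\cap B(x,4r))\ge cr^{Q-1}$. There are at least $cr^{-Q}$ disjoint balls $B(x,4r)$ with centers in $B_1$, and so
$$\sigma(Z_u)\ge c/r\ge c'\sqrt\lambda .$$
If instead $C_3\lambda^{-1/2}>1$, then $\lambda$ is bounded. Since $u$ has mean zero, it vanishes at a point $x\in B_1$ of some chart. Theorem \ref{local} applied to $u\circ\tau_{x,1}$ gives $\sigma(Z_u)\ge c\ge c'\sqrt\lambda$.

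For the middle inequality, consider a subset of $\K$ of Euclidean diameter at most $r\le1$. It lies in a left translate of $\{|z|\le r,\ |t|\le Cr\}$, and so is covered by $C/r$ balls $B(y,Cr)$. Since $r^{-1}r^{Q-1}=r^{2n}$, we have $\sigma\le C\H^{2n}$.

For the upper bound, normalize $\max_M|u|=1$. By \eqref{final}, in each chart $u$ is holomorphic in $\K^\delta$ and bounded by $e^{C\lambda}$. Suppose that $\max_\K|u|\ge e^{-C'\lambda}$ in one chart. Lemma \ref{several}(a) then gives $\int_\K|\log|u||\le C\lambda$ there. Hence $\max_\K|u|\ge e^{-C''\lambda}$ in every chart whose ball $B_1$ meets that of the first. We start from a chart in which $|u|$ attains the value $1$ on $\K$. Since $M$ is connected, finitely many steps give $\max_\K|u|\ge e^{-C\lambda}$ in all charts. This recovers, in the contact case, the tunneling estimate of Laurent and L\'eautaud \cite{LL}.

Lemma \ref{several}(a) therefore applies in every chart with $N=C\lambda$. It bounds the order of vanishing of $u$ by $C\lambda$, and on summing over the charts it gives
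$$\H^{2n}(Z_u)\le C\lambda .$$
This completes the proof of Theorem \ref{main}.

\end{document}
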